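\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{que}[thm]{Question}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\mk}{\mathfrak}
\newcommand{\eps}{\varepsilon}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\tp}{\mathsf{t}}

\begin{document}

\title[Integral zeros of systems of quadratic forms]{Covolume inequalities and integral zeros of systems of quadratic forms}
\author{Claude}
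\date{Autonomous unpublished manuscript}

\begin{abstract}
Since the work of Birch, the integral zeros of a nonsingular system of $R$ quadratic forms are known to obey the Hardy--Littlewood formula when there are enough variables. Rydin Myerson showed that $9R$ variables suffice.

We prove the formula in $4R+1$ variables, which is the square-root barrier of the circle method. We also prove it for singular systems, as soon as all nonzero rational combinations of the forms have rank at least $4R+1$; this rank condition is optimal for every $R$.

The proof bounds moments of exponential sums by means of linear inequalities attached to rational flags. It applies to bilinear equations too, and shows that the number of pairs of commuting $n\times n$ integer matrices with entries in $[-P,P]$ has order $P^{n^2+1}$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}

Let $f=(f_1,\dots,f_R)$ be polynomials of degree 2 in $d$ variables with integer coefficients. We always assume that their quadratic parts $Q=(Q_1,\dots,Q_R)$ are linearly independent. Fix a box $\mk{B}\subset\R^d$, that is, a product of bounded intervals, and let $N(P)$ be the number of zeros of $f$ in $\Z^d\cap P\mk{B}$. Writing $e(t)=e^{2\pi it}$, we have
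\[N(P)=\int_{[0,1]^R}S(\theta)\,d\theta,\qquad S(\theta)=\sum_{x\in\Z^d\cap P\mk{B}}e(\theta\cdot f(x)).\]
The circle method predicts the behavior of $N(P)$ in terms of the averages
\[G(a/q)=q^{-d}\sum_{x\in(\Z/q\Z)^d}e(a\cdot f(x)/q),\qquad I(\gamma)=\int_{\mk{B}}e(\gamma\cdot Q(x))\,dx.\]
Here and below, $a/q$ ranges over $\Q^R/\Z^R$ and is written in lowest terms.

\begin{defn}
We say that $f$ satisfies the Hardy--Littlewood formula if, for every box, the singular series $\mk{S}=\sum_{a/q}G(a/q)$ and the singular integral $\mk{J}=\int_{\R^R}I(\gamma)\,d\gamma$ converge absolutely, and for some $\delta>0$
\[N(P)=\mk{S}\mk{J}P^{d-2R}+O(P^{d-2R-\delta}).\]
\end{defn}

In this case $\mk{S}\mk{J}>0$, provided that $f$ has a nonsingular zero in $\Z_p^d$ for every prime $p$ and that $Q$ has a nonsingular zero in the interior of $\mk{B}$ (see \S\ref{s_quad}).

The sum $S(\theta)$ has about $P^d$ terms, so one expects it to have size at least $P^{d/2}$ for typical $\theta$. This is smaller than the main term only when $d\ge 4R+1$, a threshold known as the square-root barrier. It is classical that the barrier can be reached for one form, and it can also be reached for nonsingular diagonal systems \cite{BC}. The problem studied in this paper is to reach it for general systems.

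\subsection{Background with focus on the number of variables}

The system $Q$ is called nonsingular if its Jacobian matrix has rank $R$ at each nonzero complex zero. Its rational (resp.\ real) pencil is the set of linear combinations of the $Q_k$ with rational (resp.\ real) coefficients.

Birch \cite{Bir} proved the Hardy--Littlewood formula for nonsingular systems with $d\ge 2R^2+3R$. Schmidt \cite{Schm} obtained an asymptotic formula for possibly singular systems, assuming that all nonzero forms in the rational pencil have rank $>2R^2+3R$. This was lowered to $2R^2+2R$ by Dietmann \cite{Die}, see also Schindler \cite{Schi}. Bounds that are linear in $R$ are due to Rydin Myerson.

\begin{thm}[\cite{RM}]
Suppose that $Q$ defines a complete intersection. The Hardy--Littlewood formula holds for $Q$ if all nonzero forms in the real pencil have rank $>8R$. In particular it holds if $Q$ is nonsingular and $d\ge 9R$.
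\end{thm}

To our knowledge, these are the best bounds available for general $R$. For nonsingular pairs, versions of the delta method give a smoothly weighted formula when $d\ge 11$ (Munshi \cite{Mun}) and when $d\ge 10$ (Li, Rydin Myerson and Vishe \cite{LRV}). The latter work reaches $d=9$ under the generalized Lindel\"of hypothesis.

\subsection{The asymptotic formula}

Our main result is the following.

\begin{thm}\label{t_main}
Suppose that one of the following holds:
\begin{enumerate}
\item\label{i_ns} $Q$ is nonsingular and $d\ge 4R+1$;
\item\label{i_pe} every nonzero form in the rational pencil of $Q$ has rank $\ge 4R+1$.
\end{enumerate}
Then $f$ satisfies the Hardy--Littlewood formula.
\end{thm}

For every $R$, the theorem becomes false if $4R+1$ is replaced with $4R$ in (\ref{i_pe}), see Example \ref{e_sharp}. We make no such claim about (\ref{i_ns}).

\begin{cor}\label{c_hasse}
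If $d\ge 4R+1$, every smooth complete intersection of $R$ quadrics in $\mathbb{P}^{d-1}_{\Q}$ satisfies the Hasse principle and weak approximation.
\end{cor}

For $R=2$ this corollary is due to Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CSS}, and Heath-Brown \cite{HB2} extended it to $d=8$. For $R=3$ it applies to $d\ge 13$, to be compared with $d\ge 19$ in \cite{HB3}.

Both cases of Theorem \ref{t_main} come from one invariant. By a system of matrices we mean a tuple $M=(M_1,\dots,M_R)$ of linearly independent $d\times d$ integer matrices, not necessarily symmetric. Its pencils are defined as above. The system attached to $Q$ is given by $Q_k(x)=\frac12x^\tp M_kx$.

\begin{defn}\label{d_rho}
A weighting consists of two bases $(e_i)$, $(e'_j)$ of $\Q^d$ and of real numbers $w_i,w'_j\ge 0$. The weight of a nonzero matrix $A$ is
\[\omega(A)=\min\{w_i+w'_j:\ (e'_j)^\tp Ae_i\neq 0\}.\]
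The mean rank of $M$ is the largest number $\rho$ such that
\[\rho\sum_{k=1}^R\omega(A_k)\le R\Big(\sum_iw_i+\sum_jw'_j\Big)\]
for every weighting and every basis $(A_1,\dots,A_R)$ of the rational pencil.
\end{defn}

We will see that $\rho$ lies between $d$ and the smallest rank of a nonzero element of the rational pencil, and that $\rho=d$ for nonsingular systems with $R<d$ (Lemmas \ref{l_pencil} and \ref{l_ns}). So Theorem \ref{t_main} is contained in the next statement.

\begin{thm}\label{t_rho}
If the mean rank of $Q$ is $>4R$, then $f$ satisfies the Hardy--Littlewood formula.
\end{thm}

\subsection{Upper bounds for bilinear systems}

For a system of matrices $M$, let $B(P)$ be the number of pairs $(x,y)$ of integer vectors in $[-P,P]^d$ such that $y^\tp M_kx=0$ for all $k$. We always have $B(P)\gg P^d+P^{2d-2R}$ (see \S\ref{s_bil}).

\begin{thm}\label{t_bil}
For every $\eps>0$ we have $B(P)\ll P^{2d-\min(\rho,2R)+\eps}$.
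\end{thm}

The exponent is therefore the right one whenever $\rho=d$ or $\rho\ge 2R$. For the bracket of a simple Lie algebra we can remove $\eps$, which gives the following.

\begin{thm}[see Theorem \ref{t_lie}]\label{t_comm}
For every fixed $n\ge 2$, the number of pairs of commuting $n\times n$ integer matrices with entries in $[-P,P]$ is $\asymp P^{n^2+1}$.
\end{thm}

This order of magnitude was predicted by Browning, Sawin and Wang \cite{BSW}, who proved the upper bound $P^{n^2+2-2/(n+1)}$. Chapman and Mudgal \cite{CM} obtained it for $n\le 3$. In \S\ref{s_further} we also apply Theorem \ref{t_bil} to the conjugacy growth of 2-step nilpotent groups.

\subsection{Outline of the method}

Our starting point is the method used by Cornulier \cite{Cor} to compute the systolic growth of nilpotent Lie groups. There, a lattice closed under the Lie bracket is brought to unit scale by a diagonal dilation and is cut along a rational flag. Each nonzero bracket gives a linear inequality between the logarithms of the covolumes of the pieces, and the best combination of these inequalities gives the exponent. Definition \ref{d_rho} is the same kind of linear program for an arbitrary bilinear map, the inequalities being $w_i+w'_j\ge\omega(A_k)$. As in \cite{Cor}, it compares the covolumes of two lattices with the volume spanned by their products (Proposition \ref{p_vol}). Our use of this comparison is different: it serves as a lower bound for a Jacobian.

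The first step is classical. The sum $S(\theta)$ is bounded in terms of the smallest covolume $1/\alpha$ of a sublattice of a certain lattice $g_Pu_\theta\Z^{2d}$, where $g_P$ is a dilation and $u_\theta$ is unipotent. We thus have to estimate moments of $\alpha$.

Next we follow a single subspace $L\subset\R^{2d}$. The map $\theta\mapsto g_Tu_\theta L$ takes values in a compact Grassmannian and has bounded degree, so the integral of its Jacobian is bounded independently of $T$ and $L$. Proposition \ref{p_vol} shows that this Jacobian is large wherever $g_Tu_\theta$ contracts volume on $L$. This controls the moment of order $2R/\rho$ for one sublattice. We pass to all sublattices by writing $g_P$ as a product of dilations of fixed size. The minor arcs require the moment of order $1/2$, and the condition $2R/\rho<1/2$ is the hypothesis of Theorem \ref{t_rho}.

Several ingredients are borrowed. The passage from one sublattice to all of them is the system of integral inequalities of Eskin, Margulis and Mozes \cite{EMM}; a version with sharp exponents, for the space of all matrices, appears in \cite{KKLM}. Moments of $\alpha$ were applied to the exponential sum of a single quadratic form by Buterus, G\"otze, Hille and Margulis \cite{BGHM}. The idea of getting uniform integral bounds from invariant theory and B\'ezout's theorem comes from Gressman's work in harmonic analysis \cite{Gr1,Gr2}, and Proposition \ref{p_local} is close to the estimates of \cite{Gr2}. The mean rank is a variant of Derksen's $G$-stable rank \cite{Der}. As in that paper, a theorem of Kempf \cite{Kem} explains why rational flags suffice.

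\subsection{Open questions}

\begin{que}
Does Corollary \ref{c_hasse} hold for $d\ge cR$, for some $c<4$ and all large $R$?
\end{que}

\begin{que}
Does $\log B(P)/\log P$ converge for every system of matrices? If so, is the limit rational?
\end{que}

\begin{que}
Can the order of magnitude in Theorem \ref{t_comm} be improved to an asymptotic formula for every $n$?
\end{que}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Algebraic preliminaries}

From now on $M$ is a system of matrices with mean rank $\rho$, and
\[M_\theta=\sum_k\theta_kM_k,\qquad\beta=2R/\rho.\]
We write $|\cdot|$ for the sup norm, and $\|\cdot\|$ for the Euclidean norm on vectors, on matrices and on their exterior powers. Implied constants may depend on $M$, $f$, $\mk{B}$ and $\eps$.

\subsection{The mean rank}

In Definition \ref{d_rho}, the bases only intervene through the set of triples $(i,j,k)$ such that $(e'_j)^\tp A_ke_i\neq 0$. There are finitely many such sets, and for each of them the best constant is the value of a linear program with integer coefficients. Hence $\rho$ is rational. The weighting $w_i=1$, $w'_j=0$ shows that $\rho\le d$, so that $\beta d\ge 2R$.

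\begin{lem}\label{l_pencil}
If every nonzero matrix in the rational pencil has rank $\ge r$, then $\rho\ge r$.
\end{lem}
\begin{proof}
In any pair of bases, such a matrix $A$ has $r$ nonzero entries in distinct rows and distinct columns. So $r\omega(A)\le\sum w_i+\sum w'_j$. Add these inequalities for $A=A_1,\dots,A_R$.
\end{proof}

\begin{lem}\label{l_ns}
If $M$ is attached to a nonsingular system of $R<d$ quadratic forms, then $\rho=d$.
\end{lem}
\begin{proof}
Fix a weighting and a basis $(A_k)$ of the rational pencil, and put $\omega_k=\omega(A_k)$. The function $\omega$ only depends on the two filtrations of $\Q^d$ by the subspaces $\langle e_i:w_i\le s\rangle$ and $\langle e'_j:w'_j\le s\rangle$. Two filtrations always have a common adapted basis, so we can suppose that $e'_i=e_i$. Put $v_i=(w_i+w'_i)/2$. If $e_j^\tp A_ke_i\neq0$, then by symmetry $\omega_k$ is at most both $w_i+w'_j$ and $w_j+w'_i$, hence at most $v_i+v_j$. So if $q_k$ is the quadratic form of $A_k$ in the basis $(e_i)$, the forms
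\[t^{-\omega_k}q_k(t^{v_1}x_1,\dots,t^{v_d}x_d),\qquad 1\le k\le R,\]
have bounded coefficients for $0<t\le 1$.

The singular systems form a hypersurface in the space of all complex systems of $R$ quadratic forms \cite{Ben}. Its equation $\Delta$ is homogeneous, say of degree $n$, and is invariant under $\mathrm{SL}_d\times\mathrm{SL}_R$, because this group preserves the hypersurface and has no nontrivial character. So the value of $\Delta$ on the displayed system is
\[t^{n(2\sum v_i/d-\sum\omega_k/R)}\Delta(q_1,\dots,q_R).\]
This is bounded and $\Delta(q_1,\dots,q_R)\ne 0$. Hence $d\sum\omega_k\le 2R\sum v_i$, as required.
\end{proof}

\begin{lem}\label{l_irr}
Suppose that a compact group has an irreducible representation $\pi$ on $\C^d$ such that the maps $A\mapsto\pi(h)^\tp A\pi(h)$ preserve the complex span of $M$. Then $\rho=d$.
\end{lem}
\begin{proof}
Endow $\C^d$ with an invariant Hermitian norm, and the space of bilinear forms with the induced one. Order the three bases in Definition \ref{d_rho} so that $w_i$ and $w'_j$ increase and $\omega_k=\omega(A_k)$ decreases. Then the Gram--Schmidt process preserves the implication
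\[(e'_j)^\tp A_ke_i\neq 0\ \Rightarrow\ \omega_k\le w_i+w'_j.\]
So this implication holds for some orthonormal complex bases. Put $m_{ijk}=|(e'_j)^\tp A_ke_i|^2$, so that $\sum_{i,j}m_{ijk}=1$. The Hermitian form $x\mapsto\sum_{j,k}|(e'_j)^\tp A_kx|^2$ does not depend on the orthonormal bases, so it is invariant, and its trace is $R$. By Schur's lemma $\sum_{j,k}m_{ijk}=R/d$ for every $i$. Similarly $\sum_{i,k}m_{ijk}=R/d$ for every $j$. Adding the inequalities $\omega_k\le w_i+w'_j$ with coefficients $m_{ijk}$ gives $\rho\ge d$.
\end{proof}

\subsection{From flags to volumes}

We use the following theorem of Kempf \cite[Theorem 4.2 and Corollary 4.3]{Kem}. Let a connected reductive group act on an affine variety, let $Z$ be a closed invariant subvariety and let $z$ be a point, all defined over $\Q$. If the Zariski closure of the orbit of $z$ meets $Z$, then there is a one-parameter subgroup $\lambda$, defined over $\Q$, such that $\lambda(t)z$ has a limit in $Z$ when $t\to 0$.

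For $d\times d$ matrices $p,q$, define
\[W(p,q)=q^\tp M_1p\wedge\dots\wedge q^\tp M_Rp\ \in\ {\textstyle\bigwedge^R}\Mat_d.\]

\begin{prop}\label{p_vol}
For all $p,q\in\mathrm{GL}_d(\R)$ of operator norm $\le 2$, we have
\[\|W(p,q)\|\gg|\det p\,\det q|^{\beta/2}.\]
\end{prop}
\begin{proof}
Write $\beta/2=R/\rho=m/n$ with $m,n$ positive integers. The points
\[z(p,q)=\big((\det p\,\det q)^{-m}\,W(p,q)^{\otimes n},\ p,\ q\big)\]
form the orbit of the rational point $z(1,1)$ for a linear action of $\mathrm{GL}_d\times\mathrm{GL}_d$ on $(\bigwedge^R\Mat_d)^{\otimes n}\oplus\Mat_d\oplus\Mat_d$. If the proposition fails, then along some sequence the first component tends to 0, while the other two stay bounded. So the closure of the orbit meets the invariant subspace $Z=0\oplus\Mat_d\oplus\Mat_d$.

Let $(p(t),q(t))$ be the one-parameter subgroup given by Kempf's theorem. There are rational bases such that $p(t)e_i=t^{w_i}e_i$ and $q(t)e'_j=t^{w'_j}e'_j$. As $p(t)$ and $q(t)$ have limits, the exponents are nonnegative and we have a weighting. As the first component tends to 0, the order of vanishing of $W(p(t),q(t))$ at $t=0$ is $>\frac{R}{\rho}(\sum w_i+\sum w'_j)$.

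Write matrices in these bases, and order the positions $(i,j)$ so that $w_i+w'_j$ increases. Choose a basis $(A_k)$ of the rational pencil in echelon form for this order. The coordinate of $W(p(t),q(t))$ indexed by the $R$ pivot positions is a nonzero multiple of $t^{\sum\omega(A_k)}$. So $\sum\omega(A_k)>\frac{R}{\rho}(\sum w_i+\sum w'_j)$, contradicting the definition of $\rho$.
\end{proof}

\section{Exponential sums and lattices: facts and bounds}

\subsection{Dilations}\label{s_dil}

Write $\R^{2d}=X\oplus Y$ with $X=Y=\R^d$, and define
\[g_T(x,y)=(T^{-1}x,Ty),\qquad u_\theta(x,y)=(x,y+M_\theta x),\qquad\Lambda(P,\theta)=g_Pu_\theta\Z^{2d}.\]
We have $g_Tu_\theta=u_{T^2\theta}g_T$. The lattice $\Lambda(P,\theta)$ is unimodular and only depends on $\theta$ modulo $\Z^R$. In the orthogonal decomposition
\begin{equation}\label{e_dec}
{\textstyle\bigwedge^k\R^{2d}=\bigoplus_j\bigwedge^{k-j}X\otimes\bigwedge^jY},
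\end{equation}
the dilation $g_T$ acts on the $j$-th summand by $T^{2j-k}$.

For a unimodular lattice $\Lambda\subset\R^{2d}$, let $1/\alpha_k(\Lambda)$ be the smallest covolume of a subgroup of rank $k$, measured in its real span. Thus $\alpha_0=\alpha_{2d}=1$. Put $\alpha=\max_k\alpha_k$, and abbreviate $\alpha(\Lambda(P,\theta))$ to $\alpha(P,\theta)$. We need two standard facts.

First, a ball of fixed radius, with arbitrary center, contains $\ll\alpha(\Lambda)$ points of $\Lambda$. Indeed it contains $\ll\prod_i\max(1,\lambda_i^{-1})$ points, where the $\lambda_i$ are the successive minima, and $\alpha_k\ge(\lambda_1\cdots\lambda_k)^{-1}$. Second, primitive subgroups $\Delta,\Delta'$ of $\Lambda$ satisfy
\begin{equation}\label{e_sub}
\cov(\Delta\cap\Delta')\,\cov(\Delta+\Delta')\le\cov(\Delta)\,\cov(\Delta'),
\end{equation}
see \cite[Lemma 5.6]{EMM}.

\subsection{Exponential sums}

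\begin{lem}\label{l_weyl}
For $P\ge 2$ we have
\[|S(\theta)|^2\ll P^d(\log P)^d\,\alpha(P,\theta),\qquad B(P)\ll P^d\int_{[0,1]^R}\alpha(P,\theta)\,d\theta.\]
\end{lem}
\begin{proof}
Let $\langle t\rangle$ be the distance from $t$ to $\Z$. As a function of $x$, the difference $\theta\cdot(f(x+h)-f(x))$ equals $x^\tp M_\theta h$ plus a constant. Summing geometric series gives
\[|S(\theta)|^2\ll\sum_{|h|\ll P}\ \prod_{i=1}^d\frac{P}{1+P\langle(M_\theta h)_i\rangle}\le P^d\sum_{(\xi,\eta)}\ \prod_{i=1}^d\frac1{1+|\eta_i|},\]
where $(\xi,\eta)$ ranges over the points of $\Lambda(P,\theta)$ with $|\xi|\ll1$ and $|\eta|\le P$. Cutting this region into unit cubes gives the first bound.

For the second, count $y$ with the weight $\prod_i\max(0,1-|y_i|/\lceil 2P\rceil)$, which is $\ge 2^{-d}$ when $|y|\le P$. The usual bound for the Fej\'er kernel gives
\[B(P)\ll\int_{[0,1]^R}\sum_{|x|\le P}\ \prod_{i=1}^d\frac{P}{1+P^2\langle(M_\theta x)_i\rangle^2}\,d\theta.\]
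We conclude in the same way, with no logarithm since $\sum_n(1+n^2)^{-1}<\infty$.
\end{proof}

\subsection{Sublattices of small covolume}

Since the $M_k$ are linearly independent, there is an integer $D\ge 1$ such that the coordinates of $D\theta$ are fixed integral linear combinations of the entries of $M_\theta$.

\begin{lem}\label{l_major}
For $P>1$ we have $\alpha(P,\theta)\le P^d$. There is a constant $C_0\ge1$ with the following property: if $0<\kappa<1$ and $\alpha(P,\theta)\ge P^{d-\kappa}$, then there is $a/q$ with $q\le C_0P^\kappa$ and $|\theta-a/q|\le C_0P^{\kappa-2}$.
\end{lem}
\begin{proof}
Let $v$ be the exterior product of $k$ independent vectors of $\Z^{2d}$, and let $j$ be the smallest index for which $v$ has a nonzero component in (\ref{e_dec}). This component is integral and is not changed by $u_\theta$. So $\|g_Pu_\theta v\|\ge P^{j-(k-j)}$. As $k-j\le d$, this is $\ge P^{-d}$, and it is $\ge P^{1-d}$ unless $j=0$ and $k=d$.

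Now suppose that $\|g_Pu_\theta v\|\le P^{\kappa-d}$. Then $v$ is the product of the columns of an integer matrix $\binom{A}{A'}$ with square blocks and $n=|\det A|\neq0$. Up to sign, the coordinates of $u_\theta v$ with $j\le 1$ are $n$ and the entries of $nA'A^{-1}+nM_\theta$. The matrix $nA'A^{-1}$ is integral. So $n\le P^\kappa$, and the entries of $M_{n\theta}$ are within $P^{\kappa-2}$ of integers. Hence $Dn\theta$ is at distance $\ll P^{\kappa-2}$ from $\Z^R$.
\end{proof}

In the other direction, let $\iota(a/q)$ be the index in $\Z^d$ of $\{x:M_ax\equiv0\bmod q\}$, and put $\jmath(\gamma)=\det(1+M_\gamma^\tp M_\gamma)^{1/2}$. If $\theta=a/q+P^{-2}\gamma$, then $\Lambda(P,\theta)$ contains $P^{-1}(x,M_\gamma x)$ whenever $M_ax\equiv 0\bmod q$. Therefore
\begin{equation}\label{e_low}
\alpha(P,a/q+P^{-2}\gamma)\ge\frac{P^d}{\iota(a/q)\,\jmath(\gamma)}.
\end{equation}
We also have
\begin{equation}\label{e_ij}
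\iota(a/q)\gg q,\qquad\jmath(\gamma)\gg1+|\gamma|.
\end{equation}
For the first inequality, note that $\iota(a/q)M_a\equiv0\bmod q$, so that $q$ divides $D\iota(a/q)$. The second holds because $\|M_\gamma\|\gg|\gamma|$.

\section{The strategy for upper bounds}

The aim of this section is the following estimate.

\begin{thm}\label{t_mom}
For every $\eps>0$ and $P\ge1$, we have
\[\int_{[0,1]^R}\alpha(P,\theta)^\beta\,d\theta\ll P^{\beta d-2R+\eps}.\]
\end{thm}

\subsection{Covolume inequalities}

We first deal with one subspace. It is essential that the constant below is independent of $T$.

\begin{prop}\label{p_local}
There is $C_1\ge1$, depending only on $M$, such that for all $T\ge1$, all $0<k<2d$ and all nonzero decomposable $v\in\bigwedge^k\R^{2d}$,
\[\int_{[0,1]^R}\|g_Tu_\theta v\|^{-\beta}\,d\theta\le C_1T^{\beta d-2R}\|v\|^{-\beta}.\]
\end{prop}
\begin{proof}
Let $L_\theta$ be the subspace defined by $g_Tu_\theta v$, and let $\Pi_\theta$ be the orthogonal projection onto $L_\theta$. Consider the map $\Phi(\theta)=(\theta,\Pi_\theta)$ and its Jacobian $\Jac\,\Phi=\det(d\Phi^\tp d\Phi)^{1/2}$. Put
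\[r(\theta)=\|u_\theta v\|\,/\,\|g_Tu_\theta v\|.\]
On the unit cube $\|u_\theta v\|\asymp\|v\|$. So it is enough to prove, uniformly in $T$ and $v$, that
\begin{equation}\label{e_two}
\int_{[0,1]^R}\Jac\,\Phi\ll1\qquad\text{and}\qquad r(\theta)^\beta\ll T^{\beta d-2R}\,\Jac\,\Phi(\theta).
\end{equation}

We begin with the integral. The subspace $L_\theta$ is spanned by the columns of a $2d\times k$ matrix $E$ of rank $k$ that depends affinely on $\theta$, and $\Pi_\theta=E(E^\tp E)^{-1}E^\tp$. So the entries of $\Pi_\theta$ are quotients of polynomials of degree $\le 2k$, with nonvanishing denominator, and they lie in $[-1,1]$. By the Cauchy--Binet formula, $\Jac\,\Phi\le\sum_F|\det dF|$, where $F:[0,1]^R\to[-1,1]^R$ ranges over the maps made of $R$ coordinates of $\Phi$. By B\'ezout's theorem, a fiber of $F$ has at most $(2k)^R$ points at which $dF$ is invertible. The area formula then gives $\int|\det dF|\le(4k)^R$. This proves the first inequality in (\ref{e_two}).

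Now fix $\theta$ and write $\Pi=\Pi_\theta$. Let $p_0,q_0$ be the positive semidefinite $d\times d$ matrices such that $p_0^2$ is the $(X,X)$ block of $\Pi$ and $q_0^2$ is the $(Y,Y)$ block of $1-\Pi$. Their operator norms are $\le1$. They need not be invertible, so we introduce
\[p=(p_0^2+T^{-4})^{1/2},\qquad q=(q_0^2+T^{-4})^{1/2}.\]
These are invertible, have operator norm $\le2$, and differ from $p_0,q_0$ by at most $T^{-2}$ in operator norm.

Let us bound $r(\theta)$ in terms of $p$ and $q$. Let the columns of $\binom{E_X}{E_Y}$ be an orthonormal basis of $L_\theta$, so that $E_XE_X^\tp=p_0^2$. The number $r(\theta)$ is the factor by which $g_T^{-1}$ multiplies volume on $L_\theta$. Hence
\begin{align*}
r(\theta)^2&=\det(T^2E_X^\tp E_X+T^{-2}E_Y^\tp E_Y)\le T^{-2k}\det(1+T^4E_X^\tp E_X)\\
&=T^{-2k}\det(1+T^4p_0^2)=T^{4d-2k}(\det p)^2.
\end{align*}
Since $g_T$ is symmetric of determinant 1, $r(\theta)$ is also the factor by which $g_T$ multiplies volume on $L_\theta^\perp$. This subspace has dimension $2d-k$, and the same computation gives $r(\theta)^2\le T^{2k}(\det q)^2$. Therefore
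\begin{equation}\label{e_r}
r(\theta)^2\le T^{2d}\det p\,\det q.
\end{equation}

Next we differentiate $\Phi$. We have $L_{\theta+h}=(1+N_h)L_\theta$, where $N_h(x,y)=(0,T^2M_hx)$. So the derivative of $\Pi_\theta$ in the direction $h$ is the sum of $(1-\Pi)N_h\Pi$ and its transpose. These two matrices are orthogonal to each other, and
\[\|(1-\Pi)N_h\Pi\|^2=\mathrm{tr}\big(N_h^\tp(1-\Pi)N_h\Pi\big)=T^4\|q_0M_hp_0\|^2.\]
Thus $\|d\Phi(h)\|^2=\|h\|^2+2T^4\|q_0M_hp_0\|^2$. Since $\|qM_hp-q_0M_hp_0\|\ll T^{-2}\|h\|$, we get
\[T^2\|qM_hp\|\ll\|d\Phi(h)\|\qquad\text{for all }h\in\R^R.\]
The squares of both sides are positive quadratic forms in $h$. Comparing their determinants gives $T^{2R}\|W(p,q)\|\ll\Jac\,\Phi(\theta)$. Together with (\ref{e_r}) and Proposition \ref{p_vol}, this yields
\[r(\theta)^\beta\le T^{\beta d}(\det p\,\det q)^{\beta/2}\ll T^{\beta d}\|W(p,q)\|\ll T^{\beta d-2R}\,\Jac\,\Phi(\theta).\qedhere\]
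\end{proof}

\subsection{Renormalization}

The next lemma is the argument of \cite[\S5]{EMM}, in the form that we need.

\begin{lem}\label{l_iter}
Fix $b>0$, $T\ge 2$ and $K>0$. Suppose that
\[\int_{[0,1]^R}\|g_Tu_\theta v\|^{-b}\,d\theta\le K\|v\|^{-b}\]
for all $0<k<2d$ and all nonzero decomposable $v\in\bigwedge^k\R^{2d}$. Then for $T^n\le P<T^{n+1}$ we have
\[\int_{[0,1]^R}\alpha(P,\theta)^b\,d\theta\ll_{b,T,K}\ \sum_{i=0}^n(2K)^i.\]
\end{lem}
\begin{proof}
For a function $\phi$ on unimodular lattices, put $\mathcal{A}\phi(\Lambda)=\int_{[0,1]^R}\phi(g_Tu_\theta\Lambda)\,d\theta$. Let $c\ge1$ bound the operator norms of $(g_Tu_\theta)^{\pm1}$ on all exterior powers, for $\theta\in[0,1]^R$. We claim that for $0<k<2d$,
\begin{equation}\label{e_sys}
\mathcal{A}(\alpha_k^b)\le K\alpha_k^b+c^{2b}\max_{1\le j\le\min(k,2d-k)}(\alpha_{k-j}\alpha_{k+j})^{b/2}.
\end{equation}
Indeed, let $\Delta\subset\Lambda$ be a subgroup of rank $k$ with smallest covolume. Suppose first that all other primitive subgroups of rank $k$ have covolume $\ge c^2\cov(\Delta)$. Then $g_Tu_\theta\Delta$ has smallest covolume in $g_Tu_\theta\Lambda$ for every $\theta\in[0,1]^R$, and the hypothesis gives (\ref{e_sys}). Otherwise, apply (\ref{e_sub}) to $\Delta$ and another primitive subgroup of rank $k$ and covolume $<c^2\cov(\Delta)$. We obtain $\alpha_k(\Lambda)^2\le c^2\alpha_{k-j}(\Lambda)\alpha_{k+j}(\Lambda)$ for some $j\ge1$. Since $\alpha_k(g_Tu_\theta\Lambda)\le c\,\alpha_k(\Lambda)$, we get (\ref{e_sys}) again.

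Choose $0<\eta\le1$ with $2dc^{2b}\eta\le K$. Put $\phi_k=\eta^{k(2d-k)}\alpha_k^b$ and $\phi=\sum_{0<k<2d}\phi_k$. As $\phi_0=\phi_{2d}=1$, we have
\[\eta^{k(2d-k)}(\alpha_{k-j}\alpha_{k+j})^{b/2}=\eta^{j^2}(\phi_{k-j}\phi_{k+j})^{1/2}\le\eta(1+\phi).\]
So (\ref{e_sys}) gives $\mathcal{A}\phi\le2K\phi+K$, and by induction $\mathcal{A}^n\phi(\Z^{2d})\ll\sum_{i\le n}(2K)^i$. On the other hand,
\[g_Tu_{\theta_n}\cdots g_Tu_{\theta_1}=g_{T^n}u_\theta\quad\text{with}\quad\theta=\theta_1+T^{-2}\theta_2+\dots+T^{2-2n}\theta_n.\]
Integrating first in $\theta_1$ and using periodicity, we find
\[\mathcal{A}^n\phi(\Z^{2d})=\int_{[0,1]^R}\phi(\Lambda(T^n,\theta))\,d\theta.\]
Finally $\alpha(P,\theta)^b\ll_{b,T,K}1+\phi(\Lambda(T^n,\theta))$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_mom}]
Choose $T\ge2$ such that $2C_1\le T^\eps$. By Proposition \ref{p_local}, Lemma \ref{l_iter} applies with $b=\beta$ and $K=C_1T^{\beta d-2R}\ge1$. The resulting bound is $\ll(2K)^n\le P^{\beta d-2R+\eps}$.
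\end{proof}

\section{Precise estimates}

\subsection{Quadratic systems}\label{s_quad}

Here $M$ is attached to $Q$ and $\rho>4R$, so that $\sigma=\frac12-\beta$ is positive. The moment estimate first gives the convergence of $\mk{S}$ and $\mk{J}$.

\begin{lem}\label{l_tail}
For $H\ge1$ and $0<\eps<\sigma$ we have
\[\sum_{a/q:\ q>H}|G(a/q)|\ll H^{\eps-\sigma},\qquad\int_{|\gamma|>H}|I(\gamma)|\,d\gamma\ll H^{\eps-\sigma}.\]
\end{lem}
\begin{proof}
The cubes $|\theta-a/q|<\frac12P^{-2}$ with $q\le P$ are disjoint in $\R^R/\Z^R$. Integrate (\ref{e_low}), raised to the power $\beta$, over these cubes. Also integrate it over $|\theta|<\frac12$ with $a/q=0$. By Theorem \ref{t_mom}, for all $P\ge 1$ and $\eps>0$,
\begin{equation}\label{e_crit}
\sum_{a/q:\ q\le P}\iota(a/q)^{-\beta}\ll P^\eps,\qquad\int_{|\gamma|<P^2/2}\jmath(\gamma)^{-\beta}\,d\gamma\ll P^\eps.
\end{equation}

Differencing as in Lemma \ref{l_weyl} gives $|G(a/q)|^2\le\iota(a/q)^{-1}$, and
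\[|I(\gamma)|^2\ll\int_{|h|\ll1}\prod_{i=1}^d\frac{1}{1+|(M_\gamma h)_i|}\,dh\ll\frac{\log^d(2+|\gamma|)}{\jmath(\gamma)}.\]
For the last inequality, note that $h\mapsto(h,M_\gamma h)$ multiplies volume by $\jmath(\gamma)$, so the set of bounded $h$ for which $M_\gamma h$ lies in a given unit cube has measure $\ll1/\jmath(\gamma)$. By (\ref{e_ij}) we deduce
\[|G(a/q)|\ll q^{-\sigma}\iota(a/q)^{-\beta},\qquad|I(\gamma)|\ll(1+|\gamma|)^{\eps-\sigma}\jmath(\gamma)^{-\beta}\]
for every $\eps>0$. It remains to apply (\ref{e_crit}) on dyadic ranges of $q$ and $|\gamma|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_rho}]
Put $\kappa=1/(2R+4)$ and $H=C_0P^\kappa$. The major arcs are the cubes $|\theta-a/q|\le HP^{-2}$ with $q\le H$. They are disjoint for large $P$, and their total measure is $\ll H^{2R+1}P^{-2R}$. Let $\mk{m}$ be their complement in $\R^R/\Z^R$.

On $\mk{m}$ we have $\alpha(P,\theta)\le P^{d-\kappa}$, by Lemma \ref{l_major}. So Lemma \ref{l_weyl} and Theorem \ref{t_mom} give
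\[\int_{\mk{m}}|S(\theta)|\,d\theta\ll P^{d/2+\eps}\,P^{(d-\kappa)\sigma}\int_{[0,1]^R}\alpha(P,\theta)^\beta\,d\theta\ll P^{d-2R-\kappa\sigma+2\eps}.\]

On a major arc, write $\theta=a/q+P^{-2}\gamma$. Split $S(\theta)$ according to the class of $x$ modulo $q$, and compare each sum with an integral. The function $P^{-2}\gamma\cdot f(x)$ has gradient $\ll|\gamma|/P$ for $|x|\ll P$, and differs there from $\gamma\cdot Q(x/P)$ by $O(|\gamma|/P)$. Hence
\[S(\theta)=P^dG(a/q)I(\gamma)+O\big(q(1+|\gamma|)P^{d-1}\big).\]
So the major arcs contribute
\[P^{d-2R}\sum_{a/q:\ q\le H}G(a/q)\int_{|\gamma|\le H}I(\gamma)\,d\gamma+O(H^{2R+3}P^{d-2R-1}).\]
The error term is $O(P^{d-2R-\kappa})$. By Lemma \ref{l_tail}, the main term is $\mk{S}\mk{J}P^{d-2R}+O(P^{d-2R-\kappa\sigma+\eps})$. This proves the formula for every $\delta<\kappa\sigma$.
\end{proof}

Let us recall why the constant is positive under the conditions stated in the introduction. By absolute convergence, $\mk{S}$ is the absolutely convergent product of the local densities
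\[\lim_{n\to\infty}p^{-n(d-R)}\#\{x\bmod p^n:\ f(x)\equiv0\bmod p^n\}.\]
By Hensel's lemma such a density is positive if $f$ has a nonsingular zero in $\Z_p^d$. Next, $I$ is the Fourier transform of the image under $Q$ of the Lebesgue measure on $\mk{B}$. Since $I$ is integrable, this image has a continuous density, whose value at 0 is $\mk{J}$. By the implicit function theorem, this value is positive if $Q$ has a nonsingular zero in the interior of $\mk{B}$.

\begin{proof}[Proof of Corollary \ref{c_hasse}]
The variety is defined by a nonsingular system $Q$ with integer coefficients. Suppose that it has points over all completions of $\Q$. Consider a nonzero real zero $x_\infty$, and primitive zeros $x_p\in\Z_p^d$ for $p$ in a finite set. Let $m$ be a product of high powers of these primes, and choose $x_0\in\Z^d$ congruent to each $x_p$ modulo $m\Z_p^d$. The system $f(y)=Q(x_0+my)$ has quadratic part $m^2Q$, and has a nonsingular zero in $\Z_p^d$ for every prime $p$. Apply Theorem \ref{t_main} to $f$ and a small box around $x_\infty$. For large $P$ we get a zero $x_0+my$ of $Q$ that is projectively close to $x_\infty$ and to each $x_p$.
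\end{proof}

\subsection{Bilinear systems}\label{s_bil}

The solutions with $y=0$ show that $B(P)\gg P^d$. For fixed $|x|\le P$, the linear map $y\mapsto(y^\tp M_kx)_k$ takes $\ll P^{2R}$ values on the integer points with $|y|\le P/2$. Taking differences in its largest fiber gives $B(P)\gg P^{2d-2R}$.

\begin{proof}[Proof of Theorem \ref{t_bil}]
If $\rho\ge2R$, then $\beta\le1$ and $\alpha(P,\theta)\le P^{d(1-\beta)}\alpha(P,\theta)^\beta$. So Theorem \ref{t_mom} gives $\int\alpha(P,\theta)\,d\theta\ll P^{d-2R+\eps}$. If $\rho<2R$, then $\beta>1$, and H\"older's inequality gives $\int\alpha(P,\theta)\,d\theta\ll P^{d-2R/\beta+\eps}=P^{d-\rho+\eps}$. We conclude by Lemma \ref{l_weyl}.
\end{proof}

\subsection{Simple Lie algebras}

Let $\g$ be a $d$-dimensional Lie algebra over $\Q$ whose complexification $\g_\C$ is simple. Choose a basis with integral structure constants, and let $y^\tp M_kx$ be the $k$-th coordinate of $[x,y]$. Since $[\g,\g]=\g$, this is a system of $R=d$ matrices, and $B(P)$ counts commuting pairs. Lemma \ref{l_irr}, applied to the adjoint action of a compact form, gives $\rho=d$ and $\beta=2$.

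\begin{thm}\label{t_lie}
For this system we have $B(P)\asymp P^d$.
\end{thm}

The proof uses two lemmas.

\begin{lem}\label{l_pair}
If $U,U'$ are nonzero subspaces of $\g_\C$ with $[U,U']=0$, then $\dim U+\dim U'<d$.
\end{lem}
\begin{proof}
Suppose the contrary. The subspace $V=[\g_\C,U]$ is orthogonal to $U'$ for the Killing form, so $\dim V\le\dim U$. Endow $\g_\C$ with the Hermitian norm given by a compact form, and let $(z_k)$ be an orthonormal basis of this form. The operators $a_k=\mathrm{ad}\,z_k$ are skew-Hermitian, and $\sum a_k^*a_k$ is a scalar $c>0$. Denoting orthogonal projections by $\Pi_U$, $\Pi_V$, we have
\[c\dim U=\sum_k\|a_k\Pi_U\|^2=\sum_k\|\Pi_Va_k\Pi_U\|^2\le\sum_k\|\Pi_Va_k\|^2=c\dim V.\]
So equality holds, and $\Pi_Va_k(1-\Pi_U)=0$ for all $k$. Taking adjoints, we get $[\g_\C,V]\subset U$. Hence $U\cap V$ and $U+V$ are ideals. As $U$ is neither 0 nor $\g_\C$, we deduce that $\g_\C=U\oplus V$ and $[U,V]=0$. Then $V=[U,U]$, and the Jacobi identity gives $[V,V]=0$. So $V$ is central, hence zero, and $U$ is central. This is a contradiction.
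\end{proof}

For $v\in\bigwedge^k\R^{2d}$, let $\psi_v(\theta)$ be the sum of the components of $u_\theta v$ in (\ref{e_dec}) with $2j>k$. It is a polynomial in $\theta$, and $\|g_Tu_\theta v\|\ge T\|\psi_v(\theta)\|$ for $T\ge1$.

\begin{lem}\label{l_exp}
If $0<k<2d$ and $v$ is nonzero and decomposable, then $\psi_v\neq0$.
\end{lem}
\begin{proof}
Let $L$ be the subspace defined by $v$. Let $U$ be its projection to $X$, and let $U'$ be the orthogonal complement of $L\cap Y$ in $Y$. Then $k=\dim U+d-\dim U'$, and $L$ is the sum of $L\cap Y$ and of the graph of a linear map $A:U\to U'$. Let $r$ be the largest rank of the bilinear forms $y^\tp M_\theta x$ on $U\times U'$, and let it be attained at $\theta_0$.

Take $\theta=s\theta_0$ with $s$ large. The map $U\to U'$ induced by $A+M_\theta$ has rank $\ge r$, so the projection of $u_\theta L$ to $Y$ has dimension $j\ge d-\dim U'+r$. The $j$-th component of $u_\theta v$ is nonzero. If $\psi_v=0$, we thus have $2j\le k$, which gives $\dim U+\dim U'-2r\ge d$.

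Let $U_0\subset U$ and $U'_0\subset U'$ be the two kernels of the form defined by $\theta_0$. We have just shown that $\dim U_0+\dim U'_0\ge d$. We now use an argument of Flanders \cite{Fla}. For $x\in U_0$, $y\in U'_0$ and any $\theta$, border an invertible $r\times r$ block of the form $\theta_0$ with $x$ and $y$. The corresponding minor of the form $\theta_0+t\theta$ is $ct\,y^\tp M_\theta x+O(t^2)$ with $c\ne0$, and it vanishes by maximality of $r$. So $[U_0,U'_0]=0$.

By Lemma \ref{l_pair}, one of $U_0,U'_0$ is zero and the other has dimension $d$. Then $r=0$, so $U=U_0$ and $U'=U'_0$. This gives $k\in\{0,2d\}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_lie}]
Let $v$ range over the decomposable unit vectors of degree $0<k<2d$, and put
\[E_{v,T}=\{\theta\in[0,1]^R:\ \|\psi_v(\theta)\|\le T^{-1/2}\}.\]
By Lemma \ref{l_exp}, the $\psi_v$ form a compact family of nonzero polynomials. So the measure $|E_{v,T}|$ tends to 0 as $T\to\infty$, uniformly in $v$. On $E_{v,T}$ we use the Cauchy--Schwarz inequality and Proposition \ref{p_local}, in which $\beta=2$ and $\beta d=2R$. This gives
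\[\int_{[0,1]^R}\|g_Tu_\theta v\|^{-1}\,d\theta\le T^{-1/2}+(C_1|E_{v,T}|)^{1/2}.\]
For large $T$, Lemma \ref{l_iter} therefore applies with $b=1$ and $K=1/4$. It yields $\int\alpha(P,\theta)\,d\theta\ll1$, and $B(P)\ll P^d$ follows from Lemma \ref{l_weyl}. The lower bound was noted in \S\ref{s_bil}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_comm}]
The pairs in which one matrix is scalar give the lower bound. The map $A\mapsto nA-\mathrm{tr}(A)\,1$ sends commuting integer matrices of size $\le P$ to commuting elements of $\mk{sl}_n(\Z)$ of size $\ll P$, and each fiber contains $\ll P$ such matrices. Theorem \ref{t_lie} gives the upper bound $P^2\cdot P^{n^2-1}$.
\end{proof}

\subsection{Further examples}\label{s_further}

We first check that the rank condition in Theorem \ref{t_main} is optimal.

\begin{ex}\label{e_sharp}
Let $\mathcal{O}$ be the ring of integers of a number field of degree $R$. In a basis of $\mathcal{O}$, the equation $x_1x_2=x_3x_4$ is a system of $R$ quadratic forms in $d=4R$ variables. Its rational pencil consists of the forms $\mathrm{Tr}(\lambda(x_1x_2-x_3x_4))$, which have rank $4R$ for $\lambda\neq0$.

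Let $H\le P^{1/2}$ be a large power of 2. There are $\gg H^{2R}$ pairs $(a,a')$ of nonzero coprime elements of $\mathcal{O}$ of size $\ll H$ such that all conjugates of $a$ have modulus in $(H,2H]$. For each of them, there are $\gg(P/H)^{2R}$ pairs $(b,b')$ of nonzero elements such that the solution $(ab,a'b',ab',a'b)$ lies in $[-P,P]^d$. This solution determines $a/a'$, and hence $(a,a')$ up to a unit. The condition on the conjugates of $a$ then determines $H$, and leaves $O(1)$ choices for the unit. Summing over $H$, we get $N(P)\gg P^{2R}\log P$ for $\mk{B}=[-1,1]^d$. As $d-2R=2R$, the Hardy--Littlewood formula fails.
\end{ex}

We end with nilpotent groups. The conjugacy growth $c(n)$ of a finitely generated group is the number of conjugacy classes meeting the ball $\Gamma_n$ of radius $n$, see \cite{GS}. Let $\Gamma$ be finitely generated, torsion-free and nilpotent of class 2. The elements having a nontrivial power in $[\Gamma,\Gamma]$ form, together with 1, a central subgroup $Z\simeq\Z^R$, and $\Gamma/Z\simeq\Z^d$. The commutator map then defines a system of $R$ matrices. For $R=1$ the conjugacy growth was determined by Evetts \cite{Eve}, see also \cite{Van}.

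\begin{cor}
If this system has mean rank $d$, then for every $\eps>0$
\[n^{\max(d,2R)}\ll c(n)\ll n^{\max(d,2R)+\eps}.\]
\end{cor}
\begin{proof}
It is classical that $\#\Gamma_n\asymp n^{d+2R}$ and $\#(Z\cap\Gamma_n)\asymp n^{2R}$. The lower bound follows by considering $\Gamma/Z$ and $Z$.

Let $g\in\Gamma_n$, and let $m$ be the number of elements of $\Gamma_{2n}$ that commute with $g$. Conjugating $g$ by $\Gamma_n$ produces at least $\#\Gamma_n/m$ elements of $\Gamma_{3n}$, and each of them commutes with at least $m$ elements of $\Gamma_{4n}$. So $c(n)\,\#\Gamma_n$ is at most the number of commuting pairs in $\Gamma_{4n}$, which is $\ll n^{4R}B(Cn)$ for some constant $C$. Theorem \ref{t_bil} gives the upper bound.
\end{proof}

By Lemma \ref{l_irr} for the unitary group, this applies for instance to the free 2-step nilpotent group on $d\ge2$ generators. Its conjugacy growth is therefore $n^{d(d-1)+o(1)}$.

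\end{document}
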